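\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{thme}{Theorem}
\newtheorem{coro}[thme]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}
\def\si{\sigma}\def\om{\omega}\def\vep{\varepsilon}\def\vph{\varphi}
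\def\La{\Lambda}\def\oti{\otimes}\def\rti{\rtimes}

\title[Amenable actions on injective von Neumann algebras]
{Amenable actions of locally compact quantum groups on injective von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify amenable actions of locally compact quantum groups on injective von Neumann algebras up to cocycle conjugacy, after tensoring with the trivial action on the injective type II$_\infty$ factor. The complete invariant is the relative commutant of the algebra in the core of the crossed product, together with its natural symmetries. No outerness is assumed. The result applies to all flows, to all actions of amenable locally compact groups, and to all actions of compact Kac algebras and amenable discrete Kac algebras, on injective von Neumann algebras of every type.
\end{abstract}

\section{Introduction}

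The subject of this paper is the classification of actions on injective von Neumann algebras. Our aim is to find one invariant which classifies all amenable actions, outer or not, of all locally compact groups and quantum groups.

For discrete amenable groups acting on injective factors, a complete answer emerged from the works of Connes, Jones, Ocneanu, Sutherland, Takesaki, Kawahigashi and Katayama \cite{Co-outer,Jo,Oc,KwST,KtST}. Masuda and Tomatsu classified minimal actions of compact Kac algebras with amenable dual on the injective type II$_1$ factor, and a large class of actions of amenable discrete Kac algebras \cite{MT-min,MT-Kac}.

Less is known for groups which are neither discrete nor compact. Kawahigashi classified several families of flows on the injective type II$_1$ factor \cite{Kw-cent,Kw-zero}. Masuda and Tomatsu classified flows with the Rohlin property \cite{MT}, and Shimada extended this to abelian groups \cite{Sh}. Recently, Houdayer and Marrakchi completed the classification of flows on the injective type II$_1$ factor \cite{HM}, and Nishihara treated strictly outer actions of groups with a compact open subgroup \cite{Ni}. To our knowledge, there has been no classification of general flows on type III factors, and none for a general amenable locally compact group.

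One difficulty is the choice of an invariant. The classical invariants record which group elements act innerly. For a continuous group these elements may form a dense subgroup, and even when there are none, the action may be far from free \cite{Kw-zero}. A relative commutant is better suited. For an action $\al$ of $\bG$ on $M$, we consider
\begin{equation}\label{eq:intro}
M'\cap (M\rti_\al\bG)^{\sim},
\end{equation}
where the tilde denotes the core. This is the relative flow of weights, in the sense of \cite{AHHM}, of the inclusion $M\subset M\rti_\al\bG$. It carries an action of an extension $\bH$ of $\bG$ by $\R$, and an action of the dual of $\bH$. We write $\cC(\al)$ for these data (Definition \ref{defn:inv} and Remark \ref{rem:mirror}). Let $\cR_{0,1}$ be the injective factor of type II$_\infty$. Our main result is the following (Theorem \ref{thm:main}).

\begin{thme}\label{thme:main}
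Let $\al$ and $\be$ be amenable actions of a locally compact quantum group $\bG$ on injective von Neumann algebras with separable preduals. Then $\al\oti\id_{\cR_{0,1}}$ and $\be\oti\id_{\cR_{0,1}}$ are cocycle conjugate if and only if $\cC(\al)\cong\cC(\be)$.
\end{thme}

The algebras need not be factors. Amenability of an action is introduced in Definition \ref{defn:amen}, and in the most important cases it is automatic (Corollary \ref{cor:groups}).

\begin{coro}
The conclusion of Theorem \ref{thme:main} holds for all actions on injective von Neumann algebras of an amenable locally compact group or of a compact Kac algebra. Actions of an amenable discrete Kac algebra, and of the dual of an amenable locally compact group, are classified in the same sense by the invariants of their dual actions.
\end{coro}

For flows the statement reads as follows (Corollary \ref{cor:flows}).

\begin{coro}
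Up to cocycle conjugacy and tensoring with $\id_{\cR_{0,1}}$, a flow $\al$ on an injective von Neumann algebra $M$ is determined by the algebra $M'\cap(\widetilde M\rti_{\widetilde\al}\R)$ together with four flows on it: $\Ad\lambda^\al(t)$, $\Ad\lambda^\vph(t)$, and the dual flows of $\al$ and of the modular group.
\end{coro}

The factor $\cR_{0,1}$ cannot be omitted. Kawahigashi found flows on the injective type II$_1$ factor whose crossed products are of type I \cite{Kw-zero}. Tensoring with $\id_{\cR_{0,1}}$ changes this type and does not change the invariant. Many of the results quoted above need no stabilization, and in that respect they are sharper than ours.

The proof uses no Rohlin lemma, no bicentralizer and no earlier classification of actions. Its key step is Theorem \ref{thm:inner}. An equivariant endomorphism which fixes the invariant is implemented on the standard Hilbert space by a unitary. This unitary lies in the algebra generated by the left and right multiplications by the fixed point algebra. Amenability then allows us to remove the right multiplications, and the endomorphism becomes a limit of inner completely positive maps. A theorem of Haagerup turns these maps into unitaries, and an intertwining argument as in \cite{El} finishes the proof.

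Several ideas come from earlier work. The passage from completely positive maps to unitaries is Haagerup's \cite{Ha-new,Ha-lambda}. Detecting approximate innerness through left and right multiplications goes back to Connes \cite{Co-inj,Co-III1}; see also \cite{Mar}. Taking an expectation on the algebra which they generate is modelled on Popa's amenability for subfactors \cite{Po}. Lemma \ref{lem:Folner} is an equivariant relative of the theorem on co-amenable inclusions in \cite{BMO}.

The paper is arranged as follows. Section 2 collects the tools. In Section 3, we define the invariant and lift an isomorphism of invariants to an equivariant homomorphism. Section 4 contains the approximate innerness theorem, and Section 5 the classification. Applications are given in Section 6, and open problems in Section 7.

\section{Preliminary}

\subsection{Notation}
All von Neumann algebras have separable preduals. A \emph{homomorphism} is a normal unital $*$-homomorphism, and ``ucp'' means unital completely positive. The standard Hilbert space $L^2(\cM)$ is an $\cM$-bimodule by $x\xi y:=xJy^*J\xi$. For $\cP\subset\cM$ we put $\cP^o:=J\cP J$. An injective von Neumann algebra is semidiscrete \cite{Co-inj,Wa}: its identity map is a pointwise $\si$-weak limit of composites of normal ucp maps through matrix algebras.

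By Stinespring's theorem, a contractive completely positive map $\Phi$ satisfies
\begin{equation}\label{eq:Schwarz}
|\Phi(xy)-\Phi(x)\Phi(y)|^2\le\|x\|^2\big(\Phi(y^*y)-\Phi(y)^*\Phi(y)\big).
\end{equation}

Let $\tau$ be a semifinite trace on $\cP$, and let $d,d_0\in L^1(\cP)_+$ with $d_0\le1$. The \emph{cut-off} of $d$ is $c:=\min(1,d^{-1/2})$. It satisfies
\begin{equation}\label{eq:cut}
cdc\le1,\qquad \tau(d(1-c)^2)\le\tau((d-1)_+)\le\|d-d_0\|_1.
\end{equation}
A projection is called finite when its trace is finite.

\subsection{Actions and crossed products}
Let $\bH$ be a locally compact quantum group \cite{KV} with coproduct $\Delta$ and left Haar weight $\phi$. Let $\al\colon\cM\to\cM\oti L^\infty(\bH)$ be an action with fixed point algebra $\cP$, and put $T:=(\id\oti\phi)\circ\al$. A normal completely positive map $\Phi$ between algebras with actions $\al$ and $\be$ is \emph{equivariant} if $\be\circ\Phi=(\Phi\oti\id)\circ\al$. Such a map commutes with $T$.

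We say that $\al$ is \emph{dual} if there is an equivariant embedding $\iota$ of $(L^\infty(\bH),\Delta)$ into $\cM$. By \cite[Proposition 1.22]{VV}, $\al$ is then a dual action in the usual sense. We use the following facts from \cite[Sections 2--5]{Va}.

\begin{itemize}
\item[(A1)] Let $V\in B(L^2(\bH))\oti L^\infty(\bH)$ be the regular representation, so that $(\id\oti\Delta)(V)=V_{12}V_{13}$. On $\cM^s:=\cM\oti B(L^2(\bH))$ we have the action $\al^s:=\Ad V_{23}\circ\al_{13}$, a cocycle perturbation of $\al\oti\id$. It is conjugate to the bidual action, and it is dual with $\iota(L^\infty(\bH))=1\oti L^\infty(\bH)'$. Its fixed point algebra is the crossed product $\cM\rti\bH$, which contains $\al(\cM)$.

\item[(A2)] The canonical implementation $U\in B(L^2(\cM))\oti L^\infty(\bH)$ satisfies $\al(x)=U(x\oti1)U^*$ and $(J\oti\hat J)U=U^*(J\oti\hat J)$.

\item[(A3)] Suppose that $\al$ is dual. Then $T$ is a faithful normal semifinite operator valued weight onto $\cP$, and $\cM$ is generated by $\cP$ and $\iota(L^\infty(\bH))$. Let $\La$ be the GNS map of $\vph\circ T$, where $\vph$ is a faithful normal state on $\cP$. The vectors $\La(\iota(f))a$ with $a\in\cP$ are total in $L^2(\cM)$. For a dense set of functionals $\mu$ one has $(\id\oti\mu)(U)\La(x)=\La((\id\oti\mu')\al(x))$, where $\mu'$ depends only on $\mu$.

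\item[(A4)] If $\al$ is dual, then the covariant pair $(\id,U)$ integrates to an isomorphism from $\cM\rti\bH$ onto $(\cP^o)'\subset B(L^2(\cM))$.
\end{itemize}

For a group, $\al_g^s=\al_g\oti\Ad\rho(g)$ and $T=\int\al_g\,dg$, and these facts are classical.

\subsection{Modular systems}\label{subsect:model}
From now on we fix a locally compact quantum group $\bG$. Let $\al$ be an action of $\bG$ on $M$. Take a faithful normal state $\vph$ on $M$, and let $\hat\vph$ be the dual weight on $M\rti\bG$. Let $\si^0$ be the modular group of $\hat\vph\circ T$ on $M^s$.

By the duality for weights (\cite{Ya} and the appendix of \cite{BV}), $\si_t^0$ is implemented by $\Delta_{\hat\vph}^{it}=D_t(\Delta_\vph^{it}\oti\nabla^{it})$. Here $D_t\in M\oti L^\infty(\bG)$, and $\nabla$ is the modular operator of a Haar weight of the dual of $\bG$. Hence $\si_t^0\circ\iota=\iota\circ\kappa_t$ for a one-parameter group $\kappa$ of automorphisms of $\bG$ which does not depend on $\al$. This group is built from the scaling group and the modular element, and it is trivial for groups and Kac algebras. Since $\si^0$ also preserves $M\rti\bG$, we have $\al^s\circ\si_t^0=(\si_t^0\oti\kappa_t)\circ\al^s$.

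Let $\bH:=\bG\rti_\kappa\R$ be the semidirect product. Thus $\bH=\bG\times\R$ for groups and Kac algebras. An action of $\bH$ is a pair consisting of an action of $\bG$ and a flow $\si$ which obey the relation above. A map is $\bH$-equivariant if it is equivariant for both, and $T_\bH=T_\R\circ T_\bG$. Unless otherwise stated, ``equivariant'' and $T$ refer to $\bH$ from now on.

\begin{defn}
A \emph{modular system} is a von Neumann algebra $\cM$ with a dual action of $\bH$ which has the following two properties. The fixed point algebra $\cP$ is properly infinite. It carries a faithful normal semifinite trace $\tau$ such that $\si$ is the modular group of $\om:=\tau\circ T$.
\end{defn}

The \emph{model} of $\al$ is $\cM:=M^s\oti B(L^2(\R))\oti B(\ell^2)$, with the action $\al^s\oti\id\oti\id$ of $\bG$ and the flow $\si_t:=\si_t^0\oti\Ad\rho(t)\oti\id$. It is a modular system. Indeed, $\iota(L^\infty(\bG))\oti L^\infty(\R)$ is an equivariant copy of $L^\infty(\bH)$, and $\cP=(M\rti\bG)^\sim\oti B(\ell^2)$. If $k^{it}=\rho(t)$, then $\psi:=\hat\vph\oti\Tr(k\,\cdot)\oti\Tr$ is a dominant weight on $\cM^\bG$, and it equals $\tau\circ T_\R$ for a trace $\tau$ on $\cP$ \cite{CT}. Finally, $\si$ is the modular group of $\psi\circ T_\bG$.

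If $\cM$ is a modular system, then so is its tensor product with a semifinite factor on which $\bH$ acts trivially.

\subsection{Tame elements}
Let $\cM$ be a modular system and $\La$ the GNS map of $\om$. Since $\cP$ lies in the centralizer of $\om$, we have $\La(axb)=a\La(x)b$ for $a,b\in\cP$. We will use the closedness of $\La$ in the following form: if $x_i\to x$ $\si$-weakly and $\La(x_i)$ is bounded, then $\La(x_i)\to\La(x)$ weakly.

Let $\mathfrak n_T$ be the set of $y\in\cM$ for which $T(y^*y)$ is bounded. For such $y$, the map $a\mapsto\La(ya)$ extends to a bounded map from $L^2(\cP)$ to $L^2(\cM)$. We write it as $h\mapsto\La(y)h$, even if $\om(y^*y)=\infty$. Thus $\|\La(y)h\|^2=\tau(h^*T(y^*y)h)$.

We call $y$ \emph{tame} if it is entire for $\si$ and $\si_z(y),\si_z(y)^*\in\mathfrak n_T$ for all $z\in\mathbb C$. Then $y^\#:=\si_{i/2}(y)^*$ is tame as well, and $h\La(y):=J(\La(y^\#)h^*)$ extends the map $a\mapsto\La(ay)$. Hence there is a constant $K_y$ with
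\begin{equation}\label{eq:tame}
\|\La(y)h\|\le K_y\|h\|_2,\qquad\|h\La(y)\|\le K_y\|h\|_2\qquad\mbox{for }h\in L^2(\cP).
\end{equation}
Equivariant normal completely positive maps between modular systems preserve tame elements and commute with $\#$. If the map is contractive, it does not increase the natural choice of $K_y$.

For a finite projection $e\in\cP$, let $\cT_e$ be the set of tame elements of $e\cM e$. Smoothing elements of $\mathfrak n_T\cap\mathfrak n_T^*$ along $\si$ by Gaussian kernels, we see that $\La(\cT_e)$ is dense in $eL^2(\cM)e$. So the increasing union of the spaces $\La(\cT_e)$ is dense in $L^2(\cM)$.

\subsection{Almost unitary equivalence}
We recall a theorem of Haagerup \cite[Theorem 2.3]{Ha-lambda}.

\begin{thm}[Haagerup]\label{thm:Haag}
For $m\in\mathbb N$ and $\vep>0$, there is $\de>0$ with the following property. Let $\xi_1,\dots,\xi_m,\eta_1,\dots,\eta_m$ be unit vectors in a normal Hilbert bimodule over any von Neumann algebra $\cP$. Suppose that a family $(a_i)$ in $\cP$ satisfies
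\[
\sum_ia_i^*a_i=\sum_ia_ia_i^*=1,\qquad\sum_i\|a_i\eta_k-\xi_ka_i\|^2<\de\quad\mbox{for all }k.
\]
Then there is a unitary $u\in\cP$ with $\|u\eta_ku^*-\xi_k\|<\vep$ for all $k$.
\end{thm}

\begin{lem}\label{lem:Haag}
Let $m,\vep,\de$ and the vectors be as above, and let $\cP$ be semifinite and properly infinite. The same conclusion holds if there are a finite projection $e$ and finitely many $a_i\in e\cP e$ such that
\[
\sum_ia_i^*a_i\le1,\quad\sum_ia_ia_i^*\le1,\quad\mathrm{Re}\sum_i\langle\xi_ka_i,a_i\eta_k\rangle>1-\de/10\quad\mbox{for all }k.
\]
\end{lem}
\begin{proof}
Put $d:=1-\sum a_i^*a_i=d_0+(1-e)$, where $0\le d_0\le e$. Take isometries $s_j,t_j\in\cP$, $j\ge1$, with $\sum s_js_j^*=1-e$ and $\sum t_jt_j^*=1$. The operators
\[
t_1d_0^{1/2},\qquad t_j(1-d_0)^{1/2}s_j^*,\qquad t_{j+1}d_0^{1/2}s_j^*\qquad(j\ge1)
\]
form a family $(x_l)$ with $\sum x_l^*x_l=d$ and $\sum x_lx_l^*=1$. In the same way we find $(y_n)$ with $\sum y_n^*y_n=1-\sum a_ia_i^*$ and $\sum y_ny_n^*=1$. After adding the operators $b_{nl}:=y_n^*x_l$ to the family $(a_i)$, both sums are equal to $1$.

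Put $\de':=\de/10$. We have $\sum\|a_i\eta_k-\xi_ka_i\|^2<2\de'$. By the Cauchy--Schwarz inequality, both $\sum\|a_i\eta_k\|^2$ and $\sum\|\xi_ka_i\|^2$ are at least $1-2\de'$. Hence $\sum\|b_{nl}\eta_k-\xi_kb_{nl}\|^2\le8\de'$, and Theorem \ref{thm:Haag} applies.
\end{proof}

\section{The invariant and equivariant homomorphisms}

\subsection{The invariant}
Let $\cM$ be a modular system, and denote its $\bH$-action by $\al$. The algebra $\cC:=\cP'\cap\cM$ is globally invariant. The unitary $w:=(\iota\oti\id)(V_{21}^*)\in\cM\oti B(L^2(\bH))$ satisfies $V_{23}\al_{13}(w)=w_{12}$. Therefore $\Ad w$ carries the action $\al\oti\id$ to $\al^s$. We set
\[
\hat\al(c):=w(c\oti1)w^*\qquad\mbox{for }c\in\cC.
\]
Then $\hat\al(\cC)$ is the relative commutant of the fixed point algebra in $\cM^s$. That fixed point algebra contains $\cP\oti1$, so $\hat\al(\cC)\subset\cC\oti B(L^2(\bH))$. Two solutions $w$ of the equation above differ on the right by a unitary in $\cP\oti B(L^2(\bH))$. Hence $\hat\al$ does not depend on $\iota$. Since $V$ is the regular representation, $\hat\al$ is an action of the dual of $\bH$.

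\begin{defn}\label{defn:inv}
The \emph{invariant} of a modular system is the triple $(\cC,\al|_\cC,\hat\al)$. An isomorphism of invariants is an isomorphism $\ga$ of the underlying von Neumann algebras which intertwines both actions. For an action $\al$ of $\bG$, we denote by $\cC(\al)$ the invariant of its model.
\end{defn}

\begin{lem}\label{lem:inv}
If $\al\oti\id_{\cR_{0,1}}$ and $\be\oti\id_{\cR_{0,1}}$ are cocycle conjugate, then $\cC(\al)\cong\cC(\be)$.
\end{lem}
\begin{proof}
Tensoring a modular system with $\cR_{0,1}$ does not change its invariant. So we may assume that $\al$ and $\be$ are cocycle conjugate. Their bidual actions are then conjugate, and we can identify the two models as algebras with a $\bG$-action. The two flows are the modular groups of $\psi_1\circ T_\bG$ and $\psi_2\circ T_\bG$, where $\psi_1$ and $\psi_2$ are dominant weights on $\cM^\bG$. These weights are conjugate under a unitary of $\cM^\bG$ \cite[Theorem II.1.1]{CT}. Thus the models are $\bH$-equivariantly isomorphic.
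\end{proof}

\begin{rem}\label{rem:mirror}
Let $\widetilde J$ be the modular conjugation of $(M\rti\bG)^\sim$ on $L^2(M)\oti L^2(\bG)\oti L^2(\R)$. It carries the copy of $M$ in $(M\rti\bG)^\sim$ to $M'\oti1\oti1$, whose commutant is $M^s\oti B(L^2(\R))$. Thus $\widetilde J\cC\widetilde J$ is the algebra \eqref{eq:intro}.
\end{rem}

\subsection{Amenable actions}

\begin{defn}\label{defn:amen}
An action $\al$ of $\bG$ on $M$ is \emph{amenable} if there is a net of normal ucp maps $R\colon M^s\oti L^\infty(\bG)\to M^s$ such that
\[
\al^s\circ R=(R\oti\id)\circ(\id\oti\Delta),\qquad R\circ\al^s\to\id\quad\mbox{pointwise $\si$-weakly.}
\]
\end{defn}

See \cite{DD} for closely related notions. If $\al$ is amenable, so is its tensor product with a trivial action. We say that a modular system is \emph{amenable} if it is the model of an amenable action on an injective von Neumann algebra. This class is stable under tensoring with $\cR_{0,1}$.

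\begin{lem}\label{lem:expect}
Let $\cM$ be an amenable modular system. Then the following statements hold:
\begin{enumerate}
\item $\cP$ is injective;
\item For every equivariant inclusion $\cM\subset\cB$, there are equivariant normal ucp maps $E_n\colon\cB\to\cM$ with $\|\chi\circ E_n|_\cM-\chi\|\to0$ for all $\chi\in\cM_*$.
\end{enumerate}
\end{lem}
\begin{proof}
We amplify the maps $R$ so that they are defined on $\cM\oti L^\infty(\bG)$.

(1). The maps $x\mapsto R(x\oti1)$ send $\cM$ into $\cM^\bG$, and they converge to the identity on $\cM^\bG$. A cluster point is a conditional expectation, so $\cM^\bG$ is injective. The algebra $\cP$ is the fixed point algebra of a flow on $\cM^\bG$, and hence it is injective.

(2). A normal ucp map from $\cM$ to a matrix algebra extends to one on $\cB$, because normal positive functionals extend. By semidiscreteness, there are normal ucp maps $E^0\colon\cB\to\cM$ with $E^0|_\cM\to\id$ pointwise $\si$-weakly. Let $\be$ be the action of $\bG$ on $\cB$. The maps $E^1:=R\circ(E^0\oti\id)\circ\be$ are $\bG$-equivariant. Choosing first $R$ and then $E^0$, we can make $E^1|_\cM$ converge to $\id$.

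Next let $f\in C_c(\R)\subset L^\infty(\R)\subset\cM^\bG$ with $\|f\|_2=1$, and put
\[
E(x):=\int_\R\si_t\big(f^*E^1(\si_{-t}(x))f\big)\,dt\qquad\mbox{for }x\in\cB.
\]
This is an $\bH$-equivariant normal ucp map. As $E^1|_\cM\to\id$, its restriction to $\cM$ tends to the map $x\mapsto\int\si_t(f)^*x\si_t(f)\,dt$. The latter is the Schur multiplier on the tensor factor $B(L^2(\R))$ with kernel $\int\overline{f(r+t)}f(r'+t)\,dt$. It tends to $\id$ when $f$ is almost translation invariant. Finally, the maps $E$ in question form a convex set. So Mazur's theorem and the separability of $\cM_*$ give the required sequence.
\end{proof}

\subsection{Existence of equivariant homomorphisms}

\begin{lem}\label{lem:retract}
Let $\cM$ be a modular system. Let $\cB\subset\cM$ be an invariant von Neumann subalgebra which contains $\cC$ and on which the action is dual. Then there is an equivariant homomorphism $\pi_0\colon\cM\to\cB\oti B(\ell^2)$ with $\pi_0(c)=c\oti1$ for all $c\in\cC$.
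\end{lem}
\begin{proof}
Take a faithful normal state $\vph$ on $\cP$. We realize $L^2(\cM)$ and $L^2(\cB)$ as the GNS spaces of $\om_1:=\vph\circ T$ and of its restriction $\om_2$ to $\cB$. Let $I\colon L^2(\cB)\to L^2(\cM)$ be the natural isometry. By (A4), the crossed product $\cB\rti\bH\subset\cM\rti\bH$ has faithful normal representations $\varpi_1$ on $L^2(\cM)$ and $\varpi_2$ on $L^2(\cB)$. By (A3), $I$ intertwines them.

The modular group of $\om_1$ preserves $\cP$, and hence $\cC$. We claim that it agrees on $\cC$ with that of $\om_2$. By \cite[Theorem VIII.3.25]{Ta}, the relation $\si_{-i}^{\om_1}(c)=c'$ holds if and only if
\[
c\,\mathfrak n_{\om_1}^*\subset\mathfrak n_{\om_1}^*,\qquad\mathfrak n_{\om_1}c'\subset\mathfrak n_{\om_1},\qquad\om_1(cx)=\om_1(xc')\quad\mbox{for }x\in\mathfrak m_{\om_1}.
\]
When $c,c'\in\cC\subset\cB$, these conditions pass to $\om_2$. So the analytic generator of $\si^{\om_2}$ extends that of $\si^{\om_1}|_\cC$, and the claim follows from \cite[Lemma 4.4]{Ha-ovw}. For analytic $c\in\cC$ we have $\La(x)c=\La(x\si_{-i/2}(c))$ in both spaces. Hence $I(\xi c)=(I\xi)c$ for all $c\in\cC$.

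Fix $c\in\cC$. Right multiplication by $c$ on $L^2(\cB)$ commutes with right multiplication by $\cB^\bH\subset\cP$. By (A4), it equals $\varpi_2(z)$ for some $z\in\cB\rti\bH$. For $\xi\in L^2(\cB)$ and $a\in\cP$, we get
\[
\varpi_1(z)\big((I\xi)a\big)=I(\xi c)a=\big((I\xi)a\big)c.
\]
The vectors $(I\xi)a$ are total by (A3). Thus $\varpi_1(z)$ is right multiplication by $c$ on $L^2(\cM)$.

The representations $\varpi_1$ and $\varpi_2\oti1_{\ell^2}$ are faithful and have properly infinite commutants. So a unitary $S\colon L^2(\cM)\to L^2(\cB)\oti\ell^2$ intertwines them. By what we have shown, $S$ intertwines the left actions of $\cB$, the canonical implementations and the right actions of $\cC$. Put $S':=J_{\cB\oti\ell^2}SJ_\cM$, where $J_{\cB\oti\ell^2}$ is the tensor product of $J_\cB$ and a conjugation on $\ell^2$. Then $S'$ intertwines the right actions of $\cB$ and the left actions of $\cC$. By (A2), it also intertwines the canonical implementations. Hence $\pi_0(x):=S'xS'^*$ has the required properties.
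\end{proof}

\begin{prop}\label{prop:hom}
Let $\cM$ and $\cN$ be modular systems, and let $\ga\colon\cC\to\cD$ be an isomorphism of their invariants. Then $\ga$ extends to an equivariant homomorphism $\pi\colon\cM\to\cN$. Every such extension is faithful.
\end{prop}
\begin{proof}
Denote the actions by $\al$ and $\be$. Through $\Ad w$, the algebra $\cM^s$ is a modular system, and its invariant is carried by $\hat\al(\cC)$. The subalgebra $\cC^s=\cC\oti B(L^2(\bH))$ contains $\hat\al(\cC)$, and the action on it is dual. Take $\pi_0\colon\cM^s\to\cC^s\oti B(\ell^2)$ from Lemma \ref{lem:retract}. We compose the equivariant homomorphisms
\[
\cM\longrightarrow\cM^s\xrightarrow{\ \pi_0\ }\cC^s\oti B(\ell^2)\xrightarrow{\ga\oti\id\oti\id}\cN^s\oti B(\ell^2)\longrightarrow\cN\oti B(L^2(\bH)\oti\ell^2),
\]
where the first is $x\mapsto w_\cM(x\oti1)w_\cM^*$ and the last is $\Ad(w_\cN^*\oti1)$. An element $c\in\cC$ is sent in turn to
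\[
\hat\al(c),\qquad\hat\al(c)\oti1,\qquad\hat\be(\ga(c))\oti1,\qquad\ga(c)\oti1.
\]
The fixed point algebra of $\cN$ contains isometries $s_j$, $j\ge1$, with $\sum s_js_j^*=1$. They give an equivariant isomorphism $\cN\oti B(L^2(\bH)\oti\ell^2)\cong\cN$ which sends $d\oti1$ to $d$ for $d\in\cD$. This proves the existence. Faithfulness follows from $Z(\cM)\subset\cC$.
\end{proof}

The homomorphism $\pi$ need not respect the traces, and it is usually far from surjective.

\section{Approximate innerness}

\subsection{Almost central vectors}
We first show that an approximate expectation is given by an almost central vector. It is important that the ambient algebra is allowed to vary.

\begin{lem}\label{lem:Folner}
Let $\cM$ and $\cN_n$ be modular systems with fixed point algebras $\cP$ and $\cQ_n$. Let $\pi_n\colon\cM\to\cN_n$ be equivariant homomorphisms and $E_n\colon\cN_n\to\cM$ equivariant normal ucp maps. Assume that $\|\chi\circ E_n\pi_n-\chi\|\to0$ for all $\chi\in\cM_*$. For a finite projection $e\in\cP$, define $h_n\in L^2(\cQ_n)_+$ and $d_n\in L^1(\cP)_+$ by
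\[
\tau(h_nbh_n)=\tau(eE_n(b)e)\quad(b\in\cQ_n),\qquad\tau(d_na)=\tau(h_n\pi_n(a)h_n)\quad(a\in\cP).
\]
Then $\|d_n-e\|_1\to0$, and the following hold for all $x,x'\in\cT_e$:
\begin{enumerate}
\item $\|\La(\pi_n(x))h_n\|\to\|\La(x)\|$;
\item $\|\La(\pi_n(x))h_n-h_n\La(\pi_n(x))\|\to0$;
\item $\langle y\La(\pi_n(x))h_n,\La(\pi_n(x'))h_n\rangle-\langle E_n(y)\La(x),\La(x')\rangle\to0$, uniformly for $y$ in the unit ball of $\cN_n$.
\end{enumerate}
\end{lem}
\begin{proof}
The assertion on $d_n$ is the hypothesis for $\chi=\tau(e\,\cdot\,e)$, extended normally to $\cM$. We drop the index $n$. For $y\in\mathfrak n_T\subset\cN$, we have
\begin{equation}\label{eq:norm}
\|\La(y)h\|^2=\tau(eE(T(y^*y))e)=\om(eE(y^*y)e)\ge\|\La(E(y)e)\|^2.
\end{equation}
So there is a contraction $K\colon L^2(\cN)\to L^2(\cM)$ with $K(\La(y)h)=\La(E(y)e)$.

Put $\xi:=\La(\pi(x))h$. By \eqref{eq:norm}, $\|\xi\|^2=\tau(eE\pi(T(x^*x))e)\to\|\La(x)\|^2$, which is (1). The vectors $K\xi=\La(E\pi(x)e)$ converge weakly to $\La(x)$. In view of (1), they converge in norm, and $\|K^*\La(x)-\xi\|\to0$. Thus there are numbers $\vep=\vep_n\to0$ such that
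\begin{equation}\label{eq:right}
\big|\langle\La(y)h,\La(\pi(x))h\rangle-\langle\La(E(y)e),\La(x)\rangle\big|\le\vep\|\La(y)h\|\qquad\mbox{for }y\in\mathfrak n_T.
\end{equation}

(3). Let $\|y\|\le1$. By \eqref{eq:Schwarz},
\[
\|\La(E(y\pi(x))e)-E(y)K\xi\|^2\le\|\xi\|^2-\|K\xi\|^2\to0.
\]
Now apply \eqref{eq:right} with $x'$ in place of $x$ and $y\pi(x)$ in place of $y$.

(2). Let $y\in\cN$ be tame. We apply \eqref{eq:right} to $x^\#$ and $y^\#$, and then use $J$. Enlarging $\vep$ if necessary, we obtain
\[
\big|\langle h\La(y),h\La(\pi(x))\rangle-\langle\La(eE(y)),\La(x)\rangle\big|\le\vep\|h\La(y)\|.
\]
Since $x=exe$, the second inner product here equals the second one in \eqref{eq:right}.

Let $q\in\cQ$ be a finite projection which commutes with $h$ and such that $hq$ is bounded. Let $L$ and $R$ be the left and right multiplications by $hq$ on $qL^2(\cN)q$. These are commuting bounded positive operators. Put $\zeta:=\La(q\pi(x)q)$. The two inequalities, for $y\in\cT_q$, and the density of $\La(\cT_q)$ give
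\[
|\langle\eta,(R^2-L^2)\zeta\rangle|\le\vep(\|R\eta\|+\|L\eta\|)\qquad\mbox{for all }\eta\in qL^2(\cN)q.
\]
Take $\eta:=(R+L+s)^{-1}(R-L)\zeta$ and let $s\searrow0$. We get $\|(R-L)\zeta\|\le2\vep$. Now
\[
(R-L)\zeta=q\big(\La(\pi(x))h-h\La(\pi(x))\big)q,
\]
and $q$ can be made to increase to $1$. This proves (2).
\end{proof}

\subsection{Endomorphisms which fix the invariant}

\begin{thm}\label{thm:inner}
Let $\cM$ be an amenable modular system, and let $\rho\colon\cM\to\cM$ be an equivariant homomorphism with $\rho|_\cC=\id$. Then $\rho$ is a pointwise $\si$-weak limit of maps
\[
x\mapsto\sum_ib_i^*xb_i,\qquad\mbox{where }b_1,\dots,b_l\in\cP\mbox{ and }\sum_ib_i^*b_i\le1.
\]
\end{thm}
\begin{proof}
\emph{Step 1. There is a unitary $t\in\cP\vee\cP^o$ with $\rho(x)=t^*xt$ for $x\in\cM$.}

The map $\rho$ is faithful, since $Z(\cM)\subset\cC$. So $\rho\oti\id$ restricts to a faithful endomorphism $\hat\rho$ of $\cM\rti\bH$ which extends $\rho$. By (A4) we identify $\cM\rti\bH$ with $(\cP^o)'$. The commutants of this algebra and of its image under $\hat\rho$ both contain $\cP^o$, so they are properly infinite. Hence $\hat\rho=\Ad t^*$ for a unitary $t$ on $L^2(\cM)$.

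The commutant of $\cP\vee\cP^o$ is $\cP'\cap(\cM\rti\bH)$. Inside $\cM^s$, this is contained in
\[
(\cP\oti1)'\cap\cM^s=\cC\oti B(L^2(\bH)),
\]
on which $\rho\oti\id$ is the identity. Thus $t$ commutes with $(\cP\vee\cP^o)'$, and Step 1 is proved.

\medskip
\emph{Step 2. We replace $\cP^o$ by a matrix algebra.}

Put $\cB:=\cM\vee\cP^o$. The unitary $U$ implements an action on $\cB$ which extends the given one and is trivial on $\cP^o$. Each ucp map $\psi\colon M_k(\mathbb C)\to\cP^o$ defines an equivariant normal ucp map
\[
\Gamma\colon\cM\oti M_k(\mathbb C)\to\cB,\qquad\Gamma(x\oti m):=x\psi(m).
\]
We claim that $t$ is a $\si$-weak limit of elements $\Gamma(Y)$, where $k$ and $\psi$ vary and $Y$ is a contraction in $\cP\oti M_k(\mathbb C)$.

By Lemma \ref{lem:expect}, $\cP^o$ is semidiscrete. Take ucp maps $\psi'\colon\cP^o\to M_k(\mathbb C)$ and $\psi\colon M_k(\mathbb C)\to\cP^o$ with $\psi\psi'\to\id$. Let $z=\sum a_j\oti b_j\in\cP\odot\cP^o$ have minimal tensor norm at most $1$. Then $Y:=(\id\oti\psi')(z)$ is a contraction, and $\Gamma(Y)\to\sum a_jb_j$. In particular, the product map is continuous for the minimal norm. By the Kaplansky density theorem, such elements $\sum a_jb_j$ are $\si$-weakly dense in the unit ball of $\cP\vee\cP^o$. The claim follows.

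Write $\Gamma=W^*\varpi(\cdot)W$ with a representation $\varpi$ and an isometry $W$. Since $t$ is unitary,
\[
\|(\varpi(Y)W-Wt)\xi\|^2\le2\|\xi\|^2-2\mathrm{Re}\langle\Gamma(Y)\xi,t\xi\rangle\to0\qquad\mbox{for }\xi\in L^2(\cM).
\]
As $W^*\varpi(x\oti1)W=x$, we conclude that
\begin{equation}\label{eq:Gamma}
\Gamma(Y^*(x\oti1)Y)\to t^*xt=\rho(x)\quad\mbox{$\si$-weakly for all }x\in\cM.
\end{equation}

\emph{Step 3. We return to $\cM$.}

Fix a finite projection $e\in\cP$. Let $x$ run over a finite subset of the unit ball of $\cM$, and let $y,y'$ run over a finite subset of $\cT_e$. It suffices to approximate the numbers $\langle\rho(x)\La(y),\La(y')\rangle$.

Take $E_n\colon\cB\to\cM$ from Lemma \ref{lem:expect}. Each $E_n$ is normal. So by \eqref{eq:Gamma} we can choose $k_n$, $\Gamma_n$ and $Y_n$, depending on $E_n$, such that $F_n:=E_n\Gamma_n$ satisfies
\[
\langle F_n(Y_n^*(x\oti1)Y_n)\La(y),\La(y')\rangle\to\langle\rho(x)\La(y),\La(y')\rangle.
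\]
We have $F_n(\,\cdot\oti1)=E_n|_\cM$. Hence Lemma \ref{lem:Folner} applies to $F_n$ and the inclusions $\cM\oti1\subset\cM\oti M_{k_n}(\mathbb C)$. Let $h_n$ and $d_n$ be as in that lemma. Let $g_{ij}\in L^2(\cP)$ be the matrix entries of $Y_nh_n$. By (2) and (3) of the lemma,
\[
\sum_{i,j}\langle xg_{ij}\La(y),g_{ij}\La(y')\rangle\to\langle\rho(x)\La(y),\La(y')\rangle.
\]
Moreover, $\sum g_{ij}^*g_{ij}\le(\id\oti\Tr)(h_n^2)=d_n$. Let $c_n$ be the cut-off of $d_n$, and put $b_{ij}:=g_{ij}c_n$. By \eqref{eq:cut},
\[
\sum_{i,j}b_{ij}^*b_{ij}\le1,\qquad\sum_{i,j}\|g_{ij}-b_{ij}\|_2^2\le\|d_n-e\|_1\to0.
\]
In particular $b_{ij}\in\cP$. By \eqref{eq:tame}, we may replace $g_{ij}$ with $b_{ij}$ in the limit above. This completes the proof.
\end{proof}

\section{Classification of amenable actions}

Let $\cM$ and $\cN$ be modular systems with fixed point algebras $\cP$ and $\cQ$, and let $\ga$ be an isomorphism of their invariants. We denote by $\cS_\ga$ the set of maps $\Phi=b^*\pi(\cdot)b$ such that
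\begin{itemize}
\item $\pi\colon\cM\to\cN$ is an equivariant homomorphism extending $\ga$;
\item $b\in\cQ$ is a contraction;
\item $\tau\circ\Phi\le\tau$ on $\cP_+$.
\end{itemize}
Such a map satisfies $\om\circ\Phi\le\om$. Hence $\hat\Phi\La(x):=\La(\Phi(x))$ defines a contraction from $L^2(\cM)$ to $L^2(\cN)$. The set $\cS_\ga$ is stable under conjugation by unitaries of $\cQ$, and $\cS_{\ga^{-1}}\circ\cS_\ga\subset\cS_\id$.

Let $F$ be a finite set of vectors. We say that $\Phi$ is \emph{$(F,\de)$-isometric} if $\|\hat\Phi\xi\|\ge(1-\de)\|\xi\|$ for all $\xi\in F$.

\subsection{Uniqueness of almost isometric maps}

\begin{prop}\label{prop:unique}
For $m\in\mathbb N$ and $\vep>0$, there is $\de(m,\vep)>0$ with the following property. Let $\cM$ be an amenable modular system, and let $F\subset L^2(\cM)$ have at most $m$ elements. If $\Phi\in\cS_\id$ is $(F,\de(m,\vep))$-isometric, then there is a unitary $u\in\cP$ such that
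\[
\|u(\hat\Phi\xi)u^*-\xi\|\le\vep\|\xi\|\qquad\mbox{for all }\xi\in F.
\]
\end{prop}
\begin{proof}
Consider the contractions $\xi\mapsto\sum a_i^*\xi a_i$ on $L^2(\cM)$, where $(a_i)$ is a finite family in a finite corner of $\cP$ with $\sum a_i^*a_i\le1$ and $\sum a_ia_i^*\le1$. We first show that every $\hat\Phi$ with $\Phi\in\cS_\id$ lies in their weak operator closure. It is enough to test on vectors $\La(x),\La(y)$ with $x,y\in\cT_e$, for a fixed finite projection $e$.

By Theorem \ref{thm:inner}, $\Phi$ is a pointwise $\si$-weak limit of maps $\sum b_i^*\,\cdot\,b_i$ with $b_i\in\cP$ and $\sum b_i^*b_i\le1$. Put $a_i:=eb_ie$ and $d:=\sum a_ia_i^*$. For $z\in e\cP e$ we have
\[
\tau(dz)\to\tau(e\Phi(z)e)=:\tau(d_0z),
\]
and $0\le d_0\le e$ because $\tau\circ\Phi\le\tau$. The approximating maps form a convex set. By Mazur's theorem, we may therefore assume that $\|d-d_0\|_1\to0$.

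The vectors $\La(\sum a_i^*xa_i)$ have norm at most $K_x\tau(e)^{1/2}$, and $\sum a_i^*xa_i\to e\Phi(x)e$ $\si$-weakly. Hence
\[
\sum_i\langle\La(x)a_i,a_i\La(y)\rangle\to\langle\hat\Phi\La(x),\La(y)\rangle.
\]
Let $c$ be the cut-off of $d$. The family $(ca_i)$ satisfies both required inequalities, and $\sum\|a_i-ca_i\|_2^2\le\|d-d_0\|_1\to0$ by \eqref{eq:cut}. By \eqref{eq:tame}, the limit above is unchanged when $a_i$ is replaced with $ca_i$. This proves the first assertion.

Now we may assume that $F$ consists of unit vectors $\xi_k$. Let $\Phi$ be $(F,\de)$-isometric and put $\eta_k:=\hat\Phi\xi_k/\|\hat\Phi\xi_k\|$. Then $\langle\hat\Phi\xi_k,\eta_k\rangle\ge1-\de$. So there is a family as above with $\mathrm{Re}\sum\langle\xi_ka_i,a_i\eta_k\rangle>1-2\de$ for all $k$. If $\de$ is small enough in terms of $m$ and $\vep$, then Lemma \ref{lem:Haag} gives a unitary $u\in\cP$ with $\|u\eta_ku^*-\xi_k\|<\vep/2$. Since $\|\eta_k-\hat\Phi\xi_k\|\le\de$, it remains only to require $\de\le\vep/2$.
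\end{proof}

\subsection{Existence of almost isometric maps}
The tensor factor $\cR_{0,1}$ is needed only in the next proposition. The construction of the projection $p$ in its proof is Connes' trick \cite{Co-inj}.

\begin{prop}\label{prop:exist}
Let $\cM$ be an amenable modular system, and let $\cN=\cN_0\oti\cR_{0,1}$ for a modular system $\cN_0$. Let $\ga$ be an isomorphism of their invariants. For every finite set $F\subset L^2(\cM)$ and $\de>0$, the set $\cS_\ga$ contains an $(F,\de)$-isometric map.
\end{prop}
\begin{proof}
A trace preserving isomorphism $\cR_{0,1}\oti\cR_{0,1}\cong\cR_{0,1}$ induces an equivariant isomorphism $\cN\oti\cR_{0,1}\cong\cN$. It preserves $\om$ and fixes the invariant. So it suffices to construct maps with values in $\cN\oti\cR_{0,1}$. Fix a finite projection $e\in\cP$. We will find maps $\Phi_n$ with $\|\hat\Phi_n\La(x)\|\to\|\La(x)\|$ for all $x\in\cT_e$, which is enough by density.

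Take $\pi\colon\cM\to\cN$ from Proposition \ref{prop:hom}. Lemma \ref{lem:expect}, applied to $\pi(\cM)\subset\cN$, gives maps $E_n$ as in Lemma \ref{lem:Folner}. Let $h=h_n$ and $d=d_n$ be as in that lemma, and let $c$ be the cut-off of $d$.

Embed $L^\infty(0,\infty)$ into $\cR_{0,1}$ so that the trace restricts to the Lebesgue integral. Let $p\in\cQ\oti L^\infty(0,\infty)$ be the projection given by $p_s:=1_{(s,\infty)}(h^2)$. Note that $\int_0^\infty p_s\,ds=h^2$. We set
\[
b:=(\pi(c)\oti1)p,\qquad\Phi_n(x):=b^*(\pi(x)\oti1)b.
\]
For $a\in\cP_+$, we have $\tau(\Phi_n(a))=\tau(dcac)\le\tau(a)$ by \eqref{eq:cut}. Thus $\Phi_n\in\cS_\ga$. Also $\|b-p\|_2^2=\tau(d(1-c)^2)\to0$. So by \eqref{eq:tame},
\[
\|\hat\Phi_n\La(x)-\La(p(\pi(x)\oti1)p)\|\to0\qquad\mbox{for }x\in\cT_e.
\]

Let $q,L,R$ and $\zeta$ be as in the proof of Lemma \ref{lem:Folner}(2). Then
\begin{align*}
\|\La(p(\pi(x)\oti1)p)\|^2
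&\ge\int_0^\infty\|p_s\zeta p_s\|^2\,ds
=\langle\min(L^2,R^2)\zeta,\zeta\rangle\\
&\ge\|R\zeta\|^2-\|(R-L)\zeta\|\,\|(R+L)\zeta\|.
\end{align*}
Let $q$ increase to $1$, and then let $n\to\infty$. By (1) and (2) of Lemma \ref{lem:Folner}, the last expression tends to $\|\La(x)\|^2$. Since $\hat\Phi_n$ is a contraction, we are done.
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{thm:main}
Let $\al$ and $\be$ be amenable actions of $\bG$ on injective von Neumann algebras. Let $\cM$ and $\cN$ be the tensor products of their models with $\cR_{0,1}$. Then every isomorphism $\ga\colon\cC(\al)\to\cC(\be)$ extends to an equivariant isomorphism from $\cM$ onto $\cN$. In particular, $\al\oti\id_{\cR_{0,1}}$ and $\be\oti\id_{\cR_{0,1}}$ are cocycle conjugate if and only if $\cC(\al)\cong\cC(\be)$.
\end{thm}
\begin{proof}
Fix dense sequences in $L^2(\cM)$ and in $L^2(\cN)$. We construct finite sets $F_n$, numbers $\de_n>0$ and maps $\Phi_n$ for $n\ge1$. For odd $n$, $F_n\subset L^2(\cM)$ and $\Phi_n\in\cS_\ga$. For even $n$, $F_n\subset L^2(\cN)$ and $\Phi_n\in\cS_{\ga^{-1}}$. The conditions are as follows, where terms with index less than $1$ are omitted:
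\begin{itemize}
\item[$(n.1)$] $F_n$ contains $F_{n-2}$, $\hat\Phi_{n-1}(F_{n-1})$ and the first $n$ vectors of the relevant dense sequence;
\item[$(n.2)$] $\de_n\le\de_{n-1}$ and $2\de_n\le\min(1,\de(|F_n|,2^{-n}))$;
\item[$(n.3)$] $\Phi_n$ is $(F_n,\de_n)$-isometric;
\item[$(n.4)$] $\|\hat\Phi_n\hat\Phi_{n-1}\xi-\xi\|\le2^{-(n-1)}\|\xi\|$ for $\xi\in F_{n-1}$.
\end{itemize}

Suppose that the construction has been done up to $n-1$. Choose $F_n$ and $\de_n$ as in $(n.1)$ and $(n.2)$. Proposition \ref{prop:exist} provides $\Phi_n$ with $(n.3)$. The composite $\Phi_n\Phi_{n-1}$ belongs to $\cS_\id$ and is $(F_{n-1},2\de_{n-1})$-isometric. By Proposition \ref{prop:unique}, we obtain $(n.4)$ after conjugating $\Phi_n$ by a unitary of the fixed point algebra. This conjugation does not affect $(n.3)$.

For $\xi\in F_n$ we have
\begin{align*}
\|\hat\Phi_{n+2}\xi-\hat\Phi_n\xi\|
&\le\|\hat\Phi_{n+2}(\xi-\hat\Phi_{n+1}\hat\Phi_n\xi)\|+\|(\hat\Phi_{n+2}\hat\Phi_{n+1}-1)\hat\Phi_n\xi\|\\
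&\le2^{1-n}\|\xi\|.
\end{align*}
So $\hat\Phi_{2n+1}$ and $\hat\Phi_{2n}$ converge strongly to contractions $W$ and $W'$. By $(n.4)$, $W'W=1$ and $WW'=1$. Hence $W$ is unitary and $W'=W^*$.

Let $x\in\cM$ and $\xi=\La(y)\in L^2(\cM)$. By \eqref{eq:Schwarz}, for odd $n$,
\[
\|\hat\Phi_n(x\xi)-\Phi_n(x)\hat\Phi_n\xi\|^2\le\|x\|^2(\|\xi\|^2-\|\hat\Phi_n\xi\|^2)\to0.
\]
Therefore $\Phi_{2n+1}(x)\to WxW^*$ strongly, and $W\cM W^*\subset\cN$. By symmetry $W^*\cN W\subset\cM$. Thus $\Theta:=\Ad W$ is an isomorphism from $\cM$ onto $\cN$.

Each $\Phi_n$ commutes with the slices of the actions by normal functionals on $L^\infty(\bH)$. Hence so does $\Theta$, which means that $\Theta$ is equivariant. For $c\in\cC$ we have $\Phi_{2n+1}(c)=\ga(c)\Phi_{2n+1}(1)\to\ga(c)$. So $\Theta$ extends $\ga$.

Finally, the actions of $\bG$ on $\cM$ and $\cN$ are cocycle conjugate to $\al\oti\id_{\cR_{0,1}}$ and $\be\oti\id_{\cR_{0,1}}$ by (A1). This gives the ``if'' part of the last assertion. The ``only if'' part is Lemma \ref{lem:inv}.
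\end{proof}

\section{Applications}

\subsection{Groups and Kac algebras}

\begin{lem}\label{lem:auto}
Every action of an amenable locally compact group, and every action of a compact Kac algebra, is amenable in the sense of Definition \ref{defn:amen}.
\end{lem}
\begin{proof}
Let $G$ be an amenable group. For $f\in C_c(G)\subset M^s$ with $\|f\|_2=1$, put
\[
R(F):=\int_G\al_g^s\big(f^*F(g^{-1})f\big)\,dg\qquad\mbox{for }F\in M^s\oti L^\infty(G).
\]
This is a normal ucp map, and it carries right translation to $\al^s$. We have $R(\al^s(x))=\int\al_g^s(f)^*x\al_g^s(f)\,dg$. This is the Schur multiplier with kernel $\int\overline{f(rg)}f(r'g)\,dg$. By Reiter's condition, $f$ can be chosen so that the kernel tends to $1$ uniformly on compact sets. Then $R\circ\al^s\to\id$.

Let $\bG$ be a compact Kac algebra with Haar trace $\phi$ and antipode $S$. Put
\[
R(x\oti a):=(\id\oti\phi)\big(\al^s(x)(1\oti S(a))\big).
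\]
This is the compression, to the trace vector of $L^2(\bG)$, of the normal representation $x\oti a\mapsto U(x\oti JS(a)^*J)U^*$. Hence it is a normal ucp map. The antipode identity gives $R\circ\al^s=\id$, and the strong invariance of $\phi$ gives the equivariance.
\end{proof}

\begin{cor}\label{cor:groups}
Let $\al$ and $\be$ be actions of $\bG$ on injective von Neumann algebras.
\begin{enumerate}
\item If $\bG$ is an amenable locally compact group or a compact Kac algebra, then $\al\oti\id_{\cR_{0,1}}$ and $\be\oti\id_{\cR_{0,1}}$ are cocycle conjugate if and only if $\cC(\al)\cong\cC(\be)$.
\item If $\bG$ is the dual of an amenable locally compact group or an amenable discrete Kac algebra, then they are cocycle conjugate if and only if the dual actions of $\al$ and $\be$ have isomorphic invariants.
\end{enumerate}
\end{cor}
\begin{proof}
(1) follows from Theorem \ref{thm:main} and Lemma \ref{lem:auto}. In (2), $\bG$ has an invariant mean. It gives a conditional expectation from $M^s$ onto $M\rti\bG$, so the crossed products are injective. Thus (1) applies to the dual actions. By biduality, two actions are cocycle conjugate after tensoring with $\id_{\cR_{0,1}}$ if and only if their dual actions are.
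\end{proof}

\subsection{Flows}
Let $\al$ be a flow on $M$. Then $\bH=\R^2$ and $(M\rti_\al\R)^\sim=\widetilde M\rti_{\widetilde\al}\R$ \cite[Section 2]{MT}. This algebra contains the unitary groups $\lambda^\al(t)$ and $\lambda^\vph(t)$. It carries the dual flow of $\widetilde\al$ and the dual flow $\theta$ of the modular group. These give four flows on
\[
C_\al:=M'\cap(\widetilde M\rti_{\widetilde\al}\R),
\]
namely $\Ad\lambda^\al(t)$, $\Ad\lambda^\vph(t)$ and the two dual flows.

\begin{cor}\label{cor:flows}
Let $\al$ and $\be$ be flows on injective von Neumann algebras. Then $\al\oti\id_{\cR_{0,1}}$ and $\be\oti\id_{\cR_{0,1}}$ are cocycle conjugate if and only if there is an isomorphism $C_\al\to C_\be$ which intertwines the four flows.
\end{cor}
\begin{proof}
We use Remark \ref{rem:mirror}. The action of $\R^2$ on the model is implemented by $\widetilde J\lambda^\al(t)\widetilde J$ and $\widetilde J\lambda^\vph(t)\widetilde J$. The action of the dual group on $\cC$ is implemented by the characters in $\iota(L^\infty(\R^2))$. These unitaries are the canonical implementations of the two dual flows, so they commute with $\widetilde J$. Thus conjugation by $\widetilde J$ turns $\cC(\al)$ into $C_\al$ with its four flows, and Corollary \ref{cor:groups} applies.
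\end{proof}

The Rohlin flows of \cite{MT} are exactly those with the smallest invariant. No stabilization is needed for this statement.

\begin{cor}\label{cor:Rohlin}
A flow $\al$ on an injective von Neumann algebra $M$ has the Rohlin property if and only if $C_\al=Z(\widetilde M)$.
\end{cor}
\begin{proof}
If $\al$ has the Rohlin property, then each dual automorphism is a limit of inner automorphisms given by unitaries of $M$ \cite[Section 4]{MT}. Its canonical extension therefore fixes $C_\al$. Hence $C_\al=M'\cap\widetilde M=Z(\widetilde M)$ by the relative commutant theorem \cite{CT}.

Conversely, suppose that $C_\al=Z(\widetilde M)$, and let $p\in\R$. In the model $\cM$, take the character $v\in\iota(L^\infty(\R^2))$ with $\al_t(v)=e^{ipt}v$ and $\si_t(v)=v$. The automorphism $\Ad v$ is equivariant and preserves $\om$. It fixes $\cC$, since the dual flow of $\widetilde\al$ fixes $\widetilde M$. By Proposition \ref{prop:unique}, there are unitaries $u_n\in\cP$ such that $v_n:=u_nv$ satisfies $v_n\xi v_n^*\to\xi$ for all $\xi\in L^2(\cM)$. So $(v_n)$ is a central sequence with $\al_t(v_n)=e^{ipt}v_n$. The Rohlin property is not affected by cocycle perturbation or by tensoring with a type I factor \cite[Sections 2 and 4]{MT}. Hence $\al$ has the Rohlin property.
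\end{proof}

\subsection{The trivial group}
When $\bG$ is trivial, the invariant is $M'\cap\widetilde M=Z(\widetilde M)$ with the flow of weights. Theorem \ref{thm:main} then says that injective $M$ and $N$ satisfy $M\oti\cR_{0,1}\cong N\oti\cR_{0,1}$ if and only if their flows of weights are isomorphic. This is the stable form of the theorem of Connes, Krieger and Haagerup \cite{Co-inj,Kr,Ha-III1}. The proof given here treats all types at once and does not pass through the bicentralizer problem.

\section{Concluding remarks and Problems}

Theorem \ref{thm:main} is a classification up to tensoring with $\cR_{0,1}$. We have not determined when this factor can be dropped. The proof of Proposition \ref{prop:exist} shows what is at stake: the vector $h$ has to be turned into a projection without leaving the algebra.

\begin{prob}
Characterize the amenable actions which absorb the trivial action on the injective type II$_1$ factor. Does a flow on an injective factor absorb it whenever neither the factor nor the crossed product is of type I?
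\end{prob}

We have also left open the range of the invariant.

\begin{prob}
Describe intrinsically the triples of Definition \ref{defn:inv} which arise from amenable actions on injective von Neumann algebras.
\end{prob}

Corollary \ref{cor:Rohlin} is close to \cite[Conjecture 8.3]{MT}, which is stated with the commutant of $\widetilde M$ in place of that of $M$. The two relative commutants agree exactly when $\Ad\lambda^\vph(t)$ is trivial on $C_\al$. This is clear for trace preserving flows, where for the type II$_1$ factor Corollary \ref{cor:Rohlin} is contained in \cite{HM}. We have not proved it for general flows.

Outside the class of Kac algebras, amenability of the action is a real restriction. De Commer and De Ro have shown that a coamenable compact quantum group can act non-amenably \cite{DD2}. Such actions are not covered by our theorem.

\end{document}
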